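\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\s}{{\mathbf s}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\newcommand{\val}{\operatorname{val}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\gal}{\operatorname{Gal}}

\begin{document}

\title[Log K3 surfaces]{Log K3 surfaces with strong approximation}
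\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Hasse principle and strong approximation for all split, affine, log K3 surfaces over $\Q$ with nodal boundary, except for open subsets of Markov cubics. We also show that the number of positive solutions of $xyz=x^3+y^3+1$ grows faster than any power of $\log N$, contrary to a conjecture of Koll\'ar and Villalobos-Paz.
\end{abstract}

\maketitle

Skorobogatov conjectured that the rational points of a K3 surface are dense in its Brauer--Manin set. The open counterparts of K3 surfaces are the {\it log K3 surfaces.} These are the geometrically simply connected surfaces $U=X\setminus D$, where $X$ is smooth, projective and geometrically rational, and $D\in|-K_X|$ has at worst nodes. Whether their integral points behave in the same way is asked in \cite{CTWX}, where the answer is shown to be negative for $x^2+y^2+z^2-xyz=m$.

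We consider surfaces over $\Q$ with {\it nodal boundary,} meaning that $D$ has at least one node. Such a surface is {\it split} if the Galois group acts trivially on $\pic(X_{\bar\Q})$ and on the set of branches of $D$ at its nodes. We show that, for split surfaces, all failures come from the Markov family.

We say that $U$ satisfies {\it strong approximation} if $U(\Q)$ is dense in the space of finite adelic points. Then, for every integral model $\cU$, the set $\cU(\Z)$ is dense in $\prod_p\cU(\Z_p)$. In particular, the integral Hasse principle holds for all models. We say that $U$ satisfies {\it strong approximation with Brauer--Manin obstruction} if every adelic point $(P_v)$ orthogonal to $\br(U)$ can be approximated, in the finite adeles, by rational points in the connected component of $P_\infty$.

\begin{exmp}\label{S0.exmp}
Let $S_0:=(xyz=x^3+y^3+1)$ be the main example of \cite{KVP}. It satisfies strong approximation. Since $S_0$ is smooth over $\Z[\frac13]$, every solution modulo an integer prime to 3 lifts to an integer solution.
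\end{exmp}

\begin{exmp}\label{cubic.exmp}
Let $X$ be a smooth cubic surface whose 27 lines are defined over $\Q$. Let $D$ be a plane section that is either irreducible with a split node, or a line and a conic meeting at 2 rational points. Then $X\setminus D$ satisfies strong approximation.
\end{exmp}

By a {\it Markov cubic} we mean the complement of a triangle of lines in a smooth, complex, cubic surface. Its Picard number is 4.

\begin{thm}\label{split.thm}
Let $U$ be a split, affine, log K3 surface over $\Q$ with nodal boundary. Assume that $U_{\C}$ is not isomorphic to an open subset of a Markov cubic. Then $U$ satisfies strong approximation.
\end{thm}

The assumption holds whenever $U$ has Picard number $\geq 5$. Some exception is needed: by \cite{Har1}, the integral points of $(xyz=x+y+1)$ are not Zariski dense. The method also applies to many non-split surfaces.

\begin{thm}\label{nonsplit.thm}
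Let $a,b\in\Z[t]$ have degree $\geq 3$ and no multiple roots. Assume that $a(0)=b(0)=c\neq 0$, and set $S_{a,b}:=\bigl(xyz=a(x)+b(y)-c\bigr)$.
\begin{enumerate}
\item If $a$ and $b$ both have a rational root, then $S_{a,b}$ satisfies strong approximation.
\item If $c$ and the leading coefficients are $\pm1$, and $a$ or $b$ is reducible, then $S_{a,b}$ satisfies strong approximation with Brauer--Manin obstruction.
\item Let $X$ be a Del~Pezzo surface obtained from $\PP^2_{\Q}$ by blowing up a nonempty, Galois invariant set of smooth points of an irreducible cubic with a split node. Let $D$ be the birational transform of the cubic. Then $X\setminus D$ satisfies strong approximation with Brauer--Manin obstruction.
\end{enumerate}
\end{thm}

Koll\'ar and Villalobos-Paz conjecture that $S_0$ has about $c\log^2N$ integral points with $1\leq x,y\leq N$. A variant of our construction shows that no power of $\log N$ is correct, even after a thin set is discarded.

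\begin{thm}\label{count.thm}
Let $Z\subset S_0(\Q)$ be a thin set. For $N\gg 1$, the number of points of $S_0(\Z)\setminus Z$ with $1\leq x,y\leq N$ is at least
$$
\exp\Bigl((\log N)^{1/(3\log\log\log N)}\Bigr).
$$
\end{thm}

\begin{say}[Steps of the proof]
Our surfaces are the union of a torus $T=\gm^2$ and some affine lines. Theorems~\ref{split.thm} and~\ref{nonsplit.thm} follow from (\ref{main.thm}), which is stated in these terms.

A point of $T(\Q)$ is integral on $U$ if every prime occurring in its coordinates satisfies a congruence involving the other primes. One can add primes to correct these congruences, but each new prime brings a new one. Over $\Z$ there are too few units to end the process.

We remove some of the lines to get $U_0\subsetneq U$ with a loxodromic automorphism $\phi$. A $p$-adic point that reduces to a removed line is integral on $U$, but its $\phi$-orbit goes to infinity. Along this orbit $\phi^m$ acts essentially as multiplication by powers of $p$; see (\ref{regular.prop}). These powers take the place of the missing units. The primes are supplied by Section~\ref{primes.sec}, and the proof is completed in Section~\ref{approx.sec}. Section~\ref{count.sec} proves Theorem~\ref{count.thm}, and can be read independently.
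\end{say}

\begin{say}[Previous results]
Mordell and Schinzel \cite{Mor, Sch} produced solutions of $xyz=g(x,y)$ by moving points with monomial coordinates using automorphisms that are not defined over $\Z$; see \cite{KL} for this viewpoint. Our use of $\phi$ builds on this idea, and $\phi$ itself is a version of the automorphism $\sigma_g$ of \cite{KVP}. Zariski density on many of the $S_{a,b}$ is proved in \cite{KVP, KL, SGZ}. After enlarging the ground ring, \cite{Coc} proves the Hilbert property for simply connected anticanonical complements in Del~Pezzo surfaces. Existence theorems for $S$-integral points on some log K3 conic bundles are in \cite{Har2}. Failures of the Hasse principle and of strong approximation are studied in \cite{Har1, GS, LM, CTWX}.

Toric models and their mutations are taken from \cite{GHK1, GHK2}, and (\ref{markov.lem}) is close to the classification in \cite{Man}. The argument in (\ref{first.say}) is an explicit form of Harari's formal lemma \cite{Hara}. Primitive roots and prime power moduli are used in a similar way for the bounded generation of $\mathrm{SL}_2$ over rings with infinitely many units \cite{CW, Vse, MRS}. The proof of (\ref{sieve.lem}) follows Gupta and Murty \cite{GM}.

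Our method says nothing when $D$ is smooth, or about $S_{a,b}$ with both $a,b$ irreducible.
\end{say}

\section{Seeds and mutations}

\begin{notation}
Set $T:=\gm^2$ over $\Q$. For $v=(a,b)\in\Z^2$ write $\lambda^v:=(\lambda^a,\lambda^b)$ and $\chi_v(x,y):=x^{-b}y^a$. Thus $\chi_v(\lambda^w)=\lambda^{v\wedge w}$, where $v\wedge w$ is the determinant. Integer matrices act on $T$ by $g(\lambda^v)=\lambda^{gv}$. A point $t\in T(\Q_p)$ has a valuation $\val_p(t)\in\Z^2$.
\end{notation}

\begin{defn}\label{seed.defn}
A {\it seed} $\s$ is a finite list of {\it entries} $(v_j,f_j)$, where $v_j\in\Z^2$ is primitive and the {\it label} $f_j\in\Q[u]$ is nonconstant with $f_j(0)=1$. For each $v$, the product of the labels with $v_j=v$ is required to have no multiple roots. We write $\chi_j:=\chi_{v_j}$.

Take a smooth, projective, toric surface with boundary divisors $D_{\pm v_j}$ corresponding to the $\pm v_j$. Blow up the zeros of $f_j(\chi_j)$ on $D_{v_j}$, and remove the birational transform of the toric boundary. The result $U(\s)$ does not depend on the toric surface. It is the disjoint union of $T$ and curves $E_j$, where $E_j$ is geometrically a union of $\deg f_j$ affine lines. So its Euler characteristic is $\sum\deg f_j$, and its geometric fundamental group is $\Z^2/\sum\Z v_j$.

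In coordinates where $v_j=(1,0)$ we have $T\cup E_j=\bigl(xx'=f_j(y),\ y\neq0\bigr)$. Thus, given a model $\cU$, for all but finitely many $p$ a point $t\in T(\Q_p)$ lies in $\cU(\Z_p)$ provided
$$
\val_p(t)=kv_j\qtq{and} f_j\bigl(\chi_j(t)\bigr)\equiv0\bmod p^k
\qtq{for some $j$ and some $k\geq0$.}
\eqno{(\ref{seed.defn}.1)}
$$

A label is {\it balanced} if the quotients of its roots are algebraic units. Linear labels are balanced. Two entries form a {\it hyperbolic pair} if their labels are balanced and $(v_i\wedge v_j)^2\deg f_i\deg f_j\geq5$.
\end{defn}

Here is the general form of our result.

\begin{thm}\label{main.thm}
Let $\s$ be a seed with at least 3 entries, two of which form a hyperbolic pair. Assume that the $v_j$ generate $\Z^2$, and that $U(\s)$ contains no complete curve. Then $U(\s)$ satisfies strong approximation with Brauer--Manin obstruction.
\end{thm}

For $f=\prod(1-u/\gamma)$ set $f^*:=\prod(1-\gamma u)$.

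\begin{lem}[Mutation]\label{mut.lem}
Assume that $U(\s)$ contains no complete curve. Let $(v,f)$ be an entry and $n:=\deg f$. Then $\mu(t):=t\cdot f(\chi_v(t))^{-v}$ extends to an isomorphism $U(\s)\cong U(\s')$, where $\s'$ is obtained as follows.
\begin{enumerate}
\item The entry $(v,f)$ is replaced by $(-v,f^*)$.
\item Every other entry $(w,h)$ with $v\wedge w\geq0$ is unchanged.
\item If $v\wedge w<0$, then $(w,h)$ is replaced by $\bigl(w+n|v\wedge w|v,\ h(cu)\bigr)$ for some $c\in\Q^\times$.
\end{enumerate}
\end{lem}

Proof. We may take $v=(1,0)$, so $\mu(x,y)=(x/f(y),y)$. The function $y$ gives a ruling with sections $D_{\pm v}$. In the fiber over a root of $f$, the point on $D_v$ is blown up. The point on $D_{-v}$ is not, since $U(\s)$ has no complete curve. So this fiber becomes a union of two $(-1)$-curves. Contracting the one that meets $D_{-v}$, instead of the other, is the elementary transformation $\mu$. This gives (1).

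Near $y=0$ the map $\mu$ is an isomorphism, and it is the identity on the fiber, since $f(0)=1$. Near $y=\infty$ the same holds up to the monomial map $(x,y)\mapsto(x/\lambda y^n,y)$, where $\lambda$ is the leading coefficient of $f$. This gives (2--3). \qed

\medskip
Mutations do not change the lattice generated by the $v_j$.

\begin{say}[Alternating mutations]\label{alt.say}
Assume that $d:=v_1\wedge v_2>0$. Define $(e_k,h_k)$ for $k\in\Z$ by
$$
(e_1,h_1)=(v_1,f_1),\quad (e_2,h_2)=(v_2,f_2),\quad (e_{k+2},h_{k+2})=(-e_k,h_k^*).
$$
Set $n_k:=\deg h_k$, and let $\mu_k$ be the mutation at $(e_k,h_k)$. Since $e_k\wedge e_{k+1}=d$, we can perform $\mu_1,\mu_2,\dots$ in this order. After every 4 steps the first 2 entries return to their original form.

Let $w=w^{(0)}$ be any other vector of the seed, and $w^{(k)}$ its image after $k$ steps. Set $y_k(w):=-e_k\wedge w^{(k)}$. For $k\geq1$ this also equals $-e_k\wedge w^{(k-1)}$, and (\ref{mut.lem}) gives
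$$
y_{k+1}+y_{k-1}=dn_k\max\{0,y_k\}.
\eqno{(\ref{alt.say}.1)}
$$
If 4 consecutive terms were $\leq0$, they would all vanish, forcing $w=0$. So infinitely many $y_k(w)$ are positive.
\end{say}

\begin{lem}\label{growth.lem}
Let $y_0,y_1,\dots$ be rational numbers with bounded denominators, or $-\infty$. Assume that infinitely many are positive, and that $y_{k+1}+y_{k-1}=dn_ky_k$ whenever $k\geq1$ and $y_k>0$.
\begin{enumerate}
\item If $d^2n_1n_2\geq5$, then $y_k\to\infty$.
\item If $d=2$ and $n_1=n_2=1$, then either $y_k\to\infty$ or the sequence is constant.
\end{enumerate}
\end{lem}

Proof. Set $z_k:=\sqrt{n_k}\,y_k$ and $\tau:=d\sqrt{n_1n_2}\geq2$. Then $z_{k+1}+z_{k-1}=\tau z_k$ whenever $z_k>0$. If $z_k>\max\{0,z_{k-1}\}$ for some $k$, then from there on the successive differences are positive and nondecreasing, so $z_k\to\infty$.

Otherwise every positive term is at most its predecessor. Then the whole sequence is positive and nonincreasing. It takes values in a discrete set, so it is eventually constant. Hence $\tau=2$, and the recursion shows that the sequence is constant. \qed

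\begin{lem}\label{markov.lem}
Let $\s$ be a seed with linear labels, whose vectors generate $\Z^2$, and such that $U(\s)$ has no complete curve. Assume that no sequence of mutations produces a hyperbolic pair. Then, after mutations, the vectors form a sublist of a list that can be mutated to
$$
\mathbf m:=\{a,a,b,b,-a-b,-a-b\},\qtq{where $a,b$ is a basis of $\Z^2$.}
$$
\end{lem}

Proof. Mutation at $v$ adds $|v\wedge w|v$ to the vectors $w$ on one side of $\R v$. Up to a linear coordinate change, we can choose the side. By assumption, all determinants in all mutated seeds have absolute value $\leq2$. Note that mutating $\mathbf m':=\{a,-a,b,b,-b,-b\}$ at $-a$ gives a list of the form $\mathbf m$.

Assume first that determinant 2 occurs. We may take $v_1=(1,-1)$ and $v_2=(1,1)$. For any other vector $w$, the $y_k(w)$ are bounded, so $y_0(w)=y_1(w)>0$ by (\ref{growth.lem}.2). That is, $w=(-1,0)$. Mutating at $j$ copies of $w$ changes $v_1\wedge v_2$ to $2-j$, so there are at most 4 copies. Finally, mutating $\{v_1,v_2,w,w,w,w\}$ at 2 copies of $w$ gives a list of the form $\mathbf m'$.

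Assume next that all determinants are $0$ or $\pm1$. Then the vectors lie on 2 or 3 lines. Suppose that a line $\R a$ contains $k$ of the vectors, and that 2 others $u,u'$ are not on it. We claim that $k\leq2$. After mutations, all $k$ vectors equal $a$. Mutating at $u$ if necessary, we arrange that $u,u'$ are on opposite sides of $\R a$. As we mutate at the copies of $a$, the determinant $u\wedge u'$ runs through $k+1$ consecutive integers. This proves the claim.

So, if some line contains $k\geq3$ vectors, there is only 1 other vector $b$. We make the $k$ vectors equal to $a$, and then mutate at one $a$ and at $b$. We get $b-a$, $-b$, and $k-1$ copies of $a$. By the claim $k-1\leq2$, and we are done.

We are left with at most 2 vectors on each line. Suppose that there are 3 lines, and take one vector from each. If one of them is the sum of the other two, then mutating at it produces determinant 2. Thus every such triple has sum 0, and we have a sublist of $\mathbf m$. If there are 2 lines, we have a sublist of $\mathbf m$ or of $\mathbf m'$. \qed

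\begin{say}[Proof of Theorem~\ref{split.thm}, assuming (\ref{main.thm})]\label{split.pf}
Let $(X,D)$ be a split pair with $U$ affine. By \cite[Prop.1.3]{GHK1}, after repeatedly blowing up nodes of the boundary, there is a birational morphism over $\bar\Q$ to a smooth toric surface, mapping the boundary isomorphically onto the toric boundary. The contracted curves are determined by their classes, so the morphism is defined over $\Q$. The boundary components are defined over $\Q$, so the open orbit is $T$, by Hilbert's Theorem 90. No infinitely near points are blown up, since $U$ has no complete curve. Thus $U=U(\s)$ for a seed with linear labels. If $U$ is simply connected, the $v_j$ generate $\Z^2$.

If some mutation of $\s$ has a hyperbolic pair, this pair has determinant $\geq3$ in absolute value, so there is a third entry. Then (\ref{main.thm}) and (\ref{brauer.say}.2) give strong approximation.

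Otherwise we use (\ref{markov.lem}), and add the missing vectors with very general, complex, linear labels. We get a surface $U'\supset U_\C$ by blowing up very general points $P_i$ of boundary components. A complete curve in $U'$ would meet some new exceptional curve. It would then give a nonzero divisor $\sum m_iP_i$ whose class lies in the countable image of $\pic(X_\C)\to\pic(D_\C)$. This is impossible, since $\pic^0(D_\C)=\C^\times$. So (\ref{mut.lem}) applies to $U'$, and we may assume that its vectors are $\mathbf m$. Thus $U'$ is obtained from $\PP^2$ by blowing up 2 points on each coordinate line. Having no complete curves, it is a Markov cubic. \qed

In Example~\ref{cubic.exmp}, for each component of $D$ there is a line that meets it once and misses the rest of $D$. So the fundamental group, which is abelian, is trivial. The Picard number is 6 or 5, and Theorem~\ref{split.thm} applies.
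\end{say}

\begin{say}[Proof of Theorem~\ref{nonsplit.thm}, assuming (\ref{main.thm})]
The surface $S_{a,b}$ is given by the entries $\bigl((1,0),b/c\bigr)$ and $\bigl((0,1),(a/c)^*\bigr)$. Splitting a label into factors does not change the surface.

In case (2) all roots are units. Say $a=a_1a_2$, with $\deg a_1\geq2$ and $\deg a_2\geq1$. Then $a_1$ and $b$ give a hyperbolic pair, and $a_2$ gives a third entry.

In case (1) we have $v_1=v_3=(1,0)$ and $v_2=v_4=(0,1)$, with $f_1,f_2$ linear. Mutate at the entries $1,4,1,3$, in this order. By (\ref{mut.lem}), we end with $v_1\wedge v_2=1+\deg f_3\deg f_4\geq5$. So (\ref{main.thm}) applies to the final seed, and (\ref{brauer.say}.2) to the initial one.

In case (3), the complement of the plane cubic has Euler characteristic 2 and fundamental group $\Z/3$. By the first part of (\ref{split.pf}), it is given by 2 entries with linear labels and determinant $\pm3$. The points that we blow up do not lie on the closures of $E_1,E_2$, since $X\setminus D$ is affine. Thus they give a third entry. The new curves kill the fundamental group, so (\ref{main.thm}) applies. \qed
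\end{say}

\section{$p$-adic orbits}

In this section $(v_1,f_1),(v_2,f_2)$ is a hyperbolic pair as in (\ref{main.thm}), with $d=v_1\wedge v_2>0$. Let $U_0:=T\cup E_1\cup E_2$. By (\ref{alt.say}),
$$
\phi:=\mu_4\circ\mu_3\circ\mu_2\circ\mu_1
$$
is an automorphism of $U_0$.

\begin{say}[An integral form of $\phi$]\label{cover.say}
Choose roots $\beta_k$ of $h_k$ with $\beta_{k+2}=\beta_k^{-1}$, and $t_*\in T(\bar\Q)$ such that $\chi_{e_k}(t_*)=\beta_k$ for every $k$. Set $G_k(u):=h_k(\beta_ku^d)$. Since the labels are balanced, $G_k$ has coefficients in the ring $\bar\Z$ of algebraic integers, and $G_{k+2}(u)$ is a unit times $u^{dn_k}G_k(1/u)$.

Starting with variables $x_0,x_1$, define for $k\in\Z$
$$
x_{k+1}x_{k-1}=G_k(x_k)\qtq{and} t_k:=t_*\,x_k^{e_{k+1}}x_{k+1}^{e_{k+2}}.
$$
Then $\chi_{e_k}(t_{k-1})=\chi_{e_k}(t_k)=\beta_kx_k^d$ and $\mu_k(t_{k-1})=t_k$. So $(x_0,x_1)\mapsto t_0$ is an \'etale cover of $T$, and $\phi^m(t_0)=t_{4m}$.

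\medskip
{\it Claim \ref{cover.say}.1.} The ring $R:=\bar\Z[x_{k-2},x_{k-1},x_k,x_{k+1}]$ does not depend on $k$.

\medskip
This is the Laurent phenomenon \cite{FZ}. Modulo $x_kR$ we have $x_{k+1}x_{k-1}\equiv1$. So $G_{k+1}(x_{k+1})$ is congruent to a multiple of $G_{k-1}(x_{k-1})=x_kx_{k-2}$, hence to 0. Thus $x_{k+2}\in R$. By symmetry $x_{k-3}\in R$. \qed

\medskip
Taking $k=1$, we see that all the $x_k$ are Laurent polynomials in $x_0,x_1$.
\end{say}

\begin{defn}\label{regular.defn}
Given $t\in T(\Q_p)$, lift it to $(x_0,x_1)$ over a finite extension of $\Q_p$, and set $y_k(t):=-d\val_p(x_k)$. We call $t$ {\it bounded} if $y_k(t)\leq0$ for every $k$, and {\it $\kappa$-deep} if $y_k(t)\geq\kappa$ for every $k\geq1$. Here $\kappa$ is a positive integer, and we set $H_\kappa:=(1+p^\kappa\Z_p)^2\subset T(\Q_p)$.

Replacing each $h_k$ by its leading term turns $\phi$ into a map $\Phi(t)=c\cdot g(t)$, where $c\in T(\Q)$ and $g\in\mathrm{SL}_2(\Z)$. Set
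$$
g_m:=1+g+\cdots+g^{m-1}.
$$
Modulo any given integer, $g_m\equiv0$ for all sufficiently divisible $m$.

An open set $\Omega\subset U_0(\Q_p)$ is {\it regular} if there are a coset $B\subset\Omega$ of some $H_\kappa$, and a vector $w\in\Z^2$, such that
$$
p^{g_mw}B\subset\phi^m(\Omega)\qtq{for all sufficiently divisible $m>0$.}
\eqno{(\ref{regular.defn}.1)}
$$
\end{defn}

\begin{prop}\label{regular.prop}
Let $\Omega\subset U_0(\Q_p)$ be a nonempty open set.
\begin{enumerate}
\item If $\Omega$ contains a bounded point, then $\phi^m(\Omega)$ is regular for every $m\geq0$.
\item If $t$ is $\kappa$-deep, then (\ref{regular.defn}.1) holds for $\Omega=B=tH_\kappa$, with a vector $w$ such that $v_2\wedge g_mw\to\infty$.
\item In all cases, $\phi^m(\Omega)$ is regular for $m\gg1$.
\end{enumerate}
\end{prop}

Proof. Let $t\in\Omega$ be bounded, and set $X_m:=(x_{4m},\dots,x_{4m+3})$. By (\ref{cover.say}.1), $X_{m\pm1}$ are given by fixed polynomials in $X_m$ with integral coefficients. So, modulo $p^\lambda$, the sequence $X_m$ is periodic and determined by $X_0$. Every $t'$ close to $t$ has a lift with $X'_0\equiv X_0\bmod p^\lambda$. Then $t'$ is bounded, and $X'_{-m}\equiv X_0$ whenever $m$ is a multiple of the period. For $\lambda$ large, this implies that $\phi^{-m}(t')\in\Omega$. So $\Omega$ is regular, with $w=0$. For any given $m$ we can choose $t'$ with $\phi^m(t')\in T$, so $\phi^m(\Omega)$ also contains a bounded point. This proves (1).

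Next let $t$ be 1-deep, and $k\geq1$. Then $u:=\chi_{e_k}(t_{k-1})$ has larger absolute value than the roots of $h_k$. So $h_k$ maps $u(1+p^\kappa\Z_p)$ into $h_k(u)(1+p^\kappa\Z_p)$. Applying this to both $\mu_k$ and $\mu_k^{-1}$, we get $\mu_k(t_{k-1}H_\kappa)=t_kH_\kappa$. Hence
$$
\phi^m(tH_\kappa)=\phi^m(t)H_\kappa\qtq{for all $m\geq0$ and $\kappa\geq1$.}
\eqno{(\ref{regular.prop}.4)}
$$
If $t$ is $\kappa$-deep, then $h_k(u)$ agrees with its leading term up to a factor in $1+p^\kappa\Z_p$, so this coset is $\Phi^m(t)H_\kappa$. Write $\Phi(t)/t=p^wt''$ with $t''\in T(\Z_p)$. Then $\Phi^m(t)=t\,p^{g_mw}g_m(t'')$, and $g_m(t'')\in H_\kappa$ for sufficiently divisible $m$. Finally $v_2\wedge g_mw=y_{4m}(t)-y_0(t)$, which tends to infinity by (\ref{growth.lem}.1). This proves (2).

For (3), we may assume that $\Omega$ contains a point $t\in T(\Q_p)$ that is not bounded. By (\ref{cover.say}.1), among any 4 consecutive $y_k(t)$ one is positive. If $y_k(t)>0$, then the leading term of $G_k(x_k)$ dominates. So (\ref{growth.lem}.1) applies, and $y_k(t)\to\infty$. Choose $m'$ such that $\phi^{m'}(t)$ is 1-deep, and then $\kappa$ such that $\phi^{m'}(t)H_\kappa\subset\phi^{m'}(\Omega)$. By (\ref{regular.prop}.4), the same inclusion holds for every $m\geq m'$. For $m\gg1$ the point $\phi^m(t)$ is $\kappa$-deep, and (2) applies. \qed

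\section{Choosing primes}\label{primes.sec}

\begin{notation}\label{adm.not}
Let $M$ be divisible by $8d$. Let $F/\Q$ be a finite Galois extension that contains the $2d$-th roots of unity, and is unramified at the primes not dividing $M$.

We call $c\in\Q^\times$ {\it primitive} if the integers $\val_p(c)$, for $p\nmid M$, have greatest common divisor 1. Set $F_c:=F(c^{1/2d})$. For $Q$ prime to $M$, a class in $(\Z/MQ)^\times$ is {\it admissible} if it is $1$ modulo $M$ and a square modulo $Q$. We write $\zeta_n$ for a primitive $n$-th root of unity.
\end{notation}

\begin{lem}\label{kummer.lem}
Let $c$ be primitive.
\begin{enumerate}
\item If $\zeta_n\in F$, then $F(c^{1/n})/F$ is cyclic of degree $n$, and $F(c^{1/n})\cap F\Q^{\rm ab}$ has degree $\leq2$ over $F$.
\item Every admissible class is induced by an element of $\gal\bigl(F_c(\zeta_{MQ})/F_c\bigr)$. So it contains infinitely many primes that split completely in $F_c$.
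\end{enumerate}
\end{lem}

Proof. The ramification at the primes $p\nmid M$ shows that the degree is $n$. The intersection is $F(c^{1/k})$ for some $k\mid n$. Its Galois group over $F$ is central in its Galois group over $\Q$. By Kummer theory, the conjugation action is by the cyclotomic character modulo $k$. So $k\leq2$.

An admissible class is the square of a class $b\equiv1\bmod M$. Since $F$ is unramified at the primes dividing $Q$, the class $b$ lies in the image of $\gal(\bar\Q/F)$. By (1), the image of $\gal(\bar\Q/F_c)$ has index $\leq2$ in this image, so it contains $b^2$. The last claim is Chebotarev's theorem. \qed

\begin{say}[Bombieri--Vinogradov for Chebotarev classes]\label{bv.say}
We use the following result of \cite{MM}; see also \cite{MP}. Let $L/\Q$ be Galois with group $G$. Let $C$ be a conjugacy class that meets an abelian subgroup of index $\leq\Delta$, where $\Delta\geq2$. Let $\pi_C(X;q)$ be the number of primes $p\leq X$ with Frobenius class $C$ and $p\equiv1\bmod q$. Then, for $\theta<1/\Delta$ and every $A$,
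$$
\sum_{q\leq X^\theta}\Bigl|\pi_C(X;q)-\frac{|C|}{|G|}\frac{\pi(X)}{\varphi(q)}\Bigr|\ll\frac{X}{\log^AX},
$$
where the sum is over those $q$ for which $L\cap\Q(\zeta_q)=\Q$.
\end{say}

\begin{lem}\label{sieve.lem}
Let $c$ be primitive, and a unit at the primes not dividing $MQ$. Then there is a $\nu\geq1$ with the following property.

Let $\ell_0,\dots,\ell_\nu$ be distinct primes not dividing $MQ$, and $\kappa\geq1$. Let $a$ be an admissible class modulo $MQ(\ell_0\cdots\ell_\nu)^\kappa$ such that $a\not\equiv1\bmod\ell_i$ for every $i$. Then $a$ contains a prime $p$ that splits completely in $F_c$, and for which the subgroup $\Lambda_p\subset\F_p^\times$ generated by $\ell_1,\dots,\ell_\nu$ contains all squares.
\end{lem}

Proof. Set $n:=MQ$, $\Delta:=n^2[F_c:\Q]$, $\nu:=6\Delta$ and $\delta:=1/\nu$. Given the $\ell_i$, set
$$
n':=n(\ell_0\cdots\ell_\nu)^\kappa,\quad L_0:=F_c(\zeta_n,\ell_1^{1/n}),\quad L:=L_0(\zeta_{n'}).
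$$
By (\ref{kummer.lem}.2), $a$ gives an automorphism of $F_c(\zeta_{n'})/F_c$. Apply (\ref{kummer.lem}.1) with $n,F_c(\zeta_n),\ell_1$ in place of $M,F,c$. It shows that $\gal\bigl(L/F_c(\zeta_{n'})\bigr)$ contains $\ell_1^{1/n}\mapsto\zeta_n^2\ell_1^{1/n}$. So we can extend our automorphism to $\sigma\in\gal(L/\Q)$ with the following property: if $r$ is 4 or an odd prime factor of $n$, and $a\equiv1\bmod r$, then $\sigma$ moves $\ell_1^{1/r}$.

Let $C$ be the conjugacy class of $\sigma$. A prime $p$ with Frobenius class $C$ lies in $a$ and splits completely in $F_c$. The index of $\Lambda_p$ is not divisible by 4, by an odd prime factor of $n$, or by any $\ell_i$.

The subgroup $\gal(L/L_0)$ is central and has index $\leq\Delta$. Together with $\sigma$ it generates an abelian group. So (\ref{bv.say}) applies with $\theta=3\delta$ to the moduli prime to $n'$. By the linear sieve \cite[Chap.12]{FI}, there are $\gg X/\log^2X$ primes $p\leq X$ with Frobenius class $C$ such that every prime factor of $p-1$ either divides $n'$ or exceeds $X^\delta$. For each of them, either $\Lambda_p$ has index $\leq2$, or $|\Lambda_p|\leq Y:=X^{1-\delta}$.

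In the latter case, $p$ divides the numerator of $\prod_{i\geq1}\ell_i^{b_i}-1$ for some nonzero vector with $|b_i|\leq Y^{1/\nu}$. There are $O(Y)$ such numerators, each with $O(Y^{1/\nu})$ prime factors. This accounts for only $O(X^{1-\delta^2})$ primes. \qed

\section{Strong approximation}\label{approx.sec}

\begin{say}[The Brauer group]\label{brauer.say}
Let $U=U(\s)$, where the $v_j$ generate $\Z^2$. Split the labels into irreducible factors, choose roots $\gamma_j$, and set $K_j:=\Q(\gamma_j)$. A {\it $K_j$-prime} is a prime $p$ with a chosen embedding $K_j\to\Q_p$.

For smooth $Y/\Q$ there is an exact sequence
$$
0\to\br(Y)\to\br(Y\times\gm)\to H^1(Y,\Q/\Z)\to0;
$$
see \cite{CTS} for this and for purity. Also, $H^1(\gm,\Q/\Z)=H^1(\Q,\Q/\Z)\oplus\Z/2$. Thus, up to constants, every element of $\br(T)$ has the form
$$
\alpha=(\psi_1,x)+(\psi_2,y)+\varepsilon\eta,
$$
where the $\psi_i$ are Dirichlet characters, $\varepsilon\in\{0,1\}$, and $\eta$ is the quaternion algebra $(-x,-y)$. Write $\psi(x,y):=\psi_1(x)\psi_2(y)$.

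The relation $(-x,x)=0$ shows that $\eta$ is invariant under $\mathrm{GL}_2(\Z)$. So we can compute the residue along $E_j$ in coordinates where $v_j=(1,0)$. By purity, $\alpha\in\br(U)$ iff
$$
\psi(p^{v_j})\leg{-\gamma_j}{p}^{\varepsilon}=1\qtq{for every $j$ and almost all $K_j$-primes $p$.}
\eqno{(\ref{brauer.say}.1)}
$$
This leaves finitely many choices for each character $p\mapsto\psi(p^{v_j})$. So $\br(U)/\br(\Q)$ is finite.

\medskip
{\it Claim \ref{brauer.say}.2.} If the vectors with linear labels generate $\Z^2$, then every finite adelic point extends to an adelic point orthogonal to $\br(U)$.

\medskip
Indeed, $\varepsilon=0$ then implies $\psi=1$. So, up to constants, there is at most one nonzero class, and it has $\varepsilon=1$. Now $\eta$ is nontrivial on exactly one quadrant of $T(\R)$, while each $(\psi_i,\cdot)$ is nontrivial on an even number of them. So the class takes both values on $U(\R)$. \qed
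\end{say}

We now prove Theorem~\ref{main.thm}.

\begin{say}[Choosing the chart]\label{chart.say}
We are given a finite set of places $\Sigma\ni\infty$, a model $\cU$ outside $\Sigma$, and an open set $\prod_{v\in\Sigma}\Omega_v\times\prod_{p\notin\Sigma}\cU(\Z_p)$ that contains a point orthogonal to $\br(U)$. Here $\Omega_\infty$ is a connected component. We need to find a rational point in this set.

Since $\br(U)/\br(\Q)$ is finite, after enlarging $\Sigma$ and shrinking the $\Omega_v$, all points of the set are orthogonal to $\br(U)$. We may also assume that $(1,1)\in T$ is a bounded point of $\cU(\Z_p)$ for $p\notin\Sigma$. For these primes set $\Omega_p:=\cU(\Z_p)\cap U_0(\Q_p)$. For $v\in\Sigma$ we shrink $\Omega_v$ so that it lies in $U_0(\Q_v)$, with $\Omega_\infty$ a connected component of $U_0(\R)$.

Now perform $4m_0$ alternating mutations (\ref{alt.say}). This replaces $U$ by an isomorphic surface with the same hyperbolic pair, and $\Omega_v$ by $\phi^{m_0}(\Omega_v)$. For $m_0\gg1$, by (\ref{regular.prop}) and (\ref{growth.lem}.1), we achieve the following.
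\begin{enumerate}
\item $\Omega_p$ is regular for every prime $p$.
\item If $w$ is the vector of an entry outside the hyperbolic pair, then $y_k(w)\geq1$ for every $k\geq1$.
\end{enumerate}

From now on the seed is fixed, as are $U_0$ and $\phi$. We index the irreducible factors of the labels by $j\in J=\{1,2,\dots\}$. Let $J_0\subsetneq J$ be the indices that come from the hyperbolic pair, numbered so that $1,2\in J_0$ and $v_1,v_2$ keep their meaning. Let $F$ be generated by the $2d$-th roots of all roots of all labels.

By (1) we are free to enlarge $\Sigma$ again. We arrange that, outside $\Sigma$, the number $2d$ and all roots are units, $F$ is unramified, $\phi$ is an automorphism of a model $\cU_0\subset\cU$, and (\ref{seed.defn}.1) holds for both models. For $p\notin\Sigma$ and $j\notin J_0$, condition (2) and induction on $k$ show that
$$
\val_p(t)=v_j\ \Rightarrow\ y_k(t)=y_k(v_j)\mbox{ for } k\geq 1,\qtq{so $t$ is 1-deep.}
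\eqno{(\ref{chart.say}.3)}
$$

For each prime $s\in\Sigma$ take $B_s,w_s$ as in (\ref{regular.defn}.1). After shrinking, $B_s$ is a coset of $(1+M\Z_s)^2$, where $8d\mid M$ and the prime factors of $M$ are exactly the primes in $\Sigma$. Let $B_\infty\subset\Omega_\infty$ be a quadrant of $T(\R)$. We use (\ref{adm.not}) with these $M$ and $F$.
\end{say}

\begin{say}[Using the Brauer--Manin condition]\label{first.say}
Let $t_\Sigma\in T(\Z[1/M])$ have the same valuations as the $B_s$ and the same signs as $B_\infty$. There is a $\theta\in T(\Z/M)$ such that $t_\Sigma q\in\prod_{v\in\Sigma}B_v$ for every pair $q$ of positive rationals congruent to $\theta$. The Hilbert symbol $\eta_v=\pm1$ is constant on $B_v$. Let $\eta_\Sigma$ be the product of these values.

Set $\Gamma:=T(\Z/M)\times\{\pm1\}$. To a $K_j$-prime $p\notin\Sigma$ assign $\bigl(p^{v_j},\leg{-\gamma_j}{p}\bigr)\in\Gamma$. By Chebotarev's theorem for $K_j(\zeta_M,\sqrt{-\gamma_j})/K_j$, these elements form a subgroup $\Gamma_j$, and each occurs infinitely often.

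\medskip
{\it Claim \ref{first.say}.1.} $(\theta,\eta_\Sigma)=\prod_j\sigma_j$ for some $\sigma_j\in\Gamma_j$.

\medskip
Let $(\psi,\varepsilon)$ be a character of $\Gamma$ that is trivial on every $\Gamma_j$. By (\ref{brauer.say}.1), the corresponding $\alpha$ lies in $\br(U)$. At $p\notin\Sigma$ it is trivial on $(1,1)$. So its local invariants on the $B_v$, viewed as roots of unity, have product 1. Reciprocity for $(\psi_1,x)+(\psi_2,y)$ at a point $t_\Sigma q$ shows that this product is $\psi(\theta)^{-1}\eta_\Sigma^\varepsilon$. So the character is trivial on $(\theta,\eta_\Sigma)$. \qed

\medskip
Choose, one after the other, distinct $K_j$-primes $p_j\notin\Sigma$ representing the $\sigma_j$. Then
$$
t':=t_\Sigma\prod_jp_j^{v_j}\in\prod_{v\in\Sigma}B_v.
$$
The failure of (\ref{seed.defn}.1) at $p_j$ is measured by $\delta_j:=\chi_j(t')/\gamma_j\in\F_{p_j}^\times$.

\medskip
{\it Claim \ref{first.say}.2.} The $p_j$ can be chosen so that every $\delta_j$ is a square.

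\medskip
The Hilbert symbol $\eta(t')$ at $p_j$ is $\leg{-\chi_j(t')}{p_j}$, and $\prod_j\leg{-\gamma_j}{p_j}=\eta_\Sigma$. So Hilbert reciprocity gives $\prod_j\leg{\delta_j}{p_j}=1$. Next,
$$
\leg{\delta_j}{p_j}=\leg{\chi_j(t_\Sigma)/\gamma_j}{p_j}\prod_{i\neq j}\leg{p_i}{p_j}^{v_j\wedge v_i}.
$$
The element $\sigma_j$ determines $p_j$ modulo $M$, and the first factor. Since $K_j(\zeta_M,\sqrt{-\gamma_j})$ is unramified outside $\Sigma$, we can prescribe the symbols $\leg{p_j}{p_i}$ for $i<j$ arbitrarily. These determine the $\leg{p_i}{p_j}$ by quadratic reciprocity.

Join $i$ and $j$ by an edge if $v_i\wedge v_j$ is odd. Changing the prescribed symbol of an edge changes the signs $\leg{\delta}{p}$ at its 2 ends, and no others. The graph is connected, since the $v_j$ are nonzero modulo 2 and span $(\Z/2)^2$. As the product of the signs is 1, we can make all of them 1. \qed
\end{say}

\begin{say}[Reducing to $2d$-th powers]\label{second.say}
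Since the $v_j$ generate $\Z^2$, there are integers $m_{ij}$ such that $\sum_jm_{ij}(v_i\wedge v_j)=1$ for every $i$. In particular, the $\chi_j(t')$ are primitive, and they stay so if $t'$ is multiplied by powers of new primes.

Using (\ref{kummer.lem}.2), choose new primes $q_j$ for $j\in J$, one after the other, such that
\begin{enumerate}
\item $q_j\equiv1$ modulo $Mq_1\cdots q_{j-1}$,
\item $q_j\equiv\delta_i^{-m_{ij}}\bmod p_i$ for every $i$, and
\item $q_j$ splits completely in $F_c$, where $c=\chi_j\bigl(t'\prod_{i<j}q_i^{v_i}\bigr)$.
\end{enumerate}
Here and below, for a completely split prime we fix an embedding of the field into the corresponding completion of $\Q$. Set $t^0:=t'\prod_jq_j^{v_j}$ and $Q:=\prod_jp_jq_j$. Then $t^0\in\prod_{v\in\Sigma}B_v$. Moreover $\chi_j(t^0)/\gamma_j$ is $1$ modulo $p_j$, and a $2d$-th power modulo $q_j$.

So there is a $u\in T(\Z/Q)$ such that $\chi_j(t^0u^{2d})\equiv\gamma_j$ modulo $p_j$ and modulo $q_j$, for every $j$. Since $d\Z^2\subset\Z v_1+\Z v_2$, we can write
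$$
u^{2d}=a_1^{v_1}a_2^{v_2}\qtq{where $a_1,a_2$ are squares in $(\Z/Q)^\times$.}
$$
We view $a_1,a_2$ as admissible classes modulo $MQ$.
\end{say}

\begin{say}[The substitute for units]\label{units.say}
For $s\in\{p_j,q_j\}$ set $B_s:=t^0u^{2d}H_1\subset T(\Q_s)$. Then $B_s\subset\cU(\Z_s)$ by (\ref{seed.defn}.1). If $j\in J_0$, redefine $\Omega_s:=\cU_0(\Z_s)$ and set $w_s:=0$. If $j\notin J_0$, redefine $\Omega_s:=B_s$, and take $w_s$ from (\ref{chart.say}.3) and (\ref{regular.prop}.2). Now (\ref{regular.defn}.1) holds for every prime $s\mid MQ$. Set
$$
\epsilon_m:=\prod_{s\mid MQ}s^{g_mw_s}=g_m(\epsilon_1)\in T(\Q).
$$
Since $J_0\neq J$, the valuation of $\chi_2(\epsilon_m)$ at some prime tends to infinity with $m$.

We look for a point of the form
$$
t:=t^0\epsilon_mA_1^{v_1}A_2^{v_2},
$$
where $A_1,A_2$ are coprime, positive integers and $A_i\equiv a_i\bmod MQ$. If $m$ is sufficiently divisible (independently of the $A_i$), then $t\in s^{g_mw_s}B_s$ for every $s\mid MQ$, and $\phi^m$ preserves $\Omega_\infty$. Hence $\phi^{-m}(t)\in\Omega_v$ for $v=\infty$ and for $v\mid MQ$.

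At all other primes $\phi$ is an automorphism of $\cU_0$. So $\phi^{-m}(t)$ is the point we need if $t$ satisfies (\ref{seed.defn}.1) at the primes dividing $A_1A_2$. Set $c_i:=\chi_i(t^0)$ and $\xi_i:=c_i/\gamma_i$. It is enough that the prime factors of $A_i$ be $K_i$-primes, and that
$$
\xi_1\chi_1(\epsilon_m)A_2^d\equiv1\bmod A_1,
\eqno{(\ref{units.say}.1)}
$$
$$
\xi_2\chi_2(\epsilon_m)\equiv A_1^d\bmod A_2.
\eqno{(\ref{units.say}.2)}
$$
\end{say}

\begin{say}[End of the proof of Theorem~\ref{main.thm}]
Write $\xi_i=\rho_i^{2d}$ with $\rho_i\in F_{c_i}$. Take $\nu$ from (\ref{sieve.lem}), applied to $c_1$ and $Q$. We make 4 choices in turn.

\smallskip
{\it The prime factors of $A_2$.} By (\ref{kummer.lem}.2), there are distinct primes $\ell_0,\dots,\ell_\nu$ that split completely in $F_{c_2}$, with $\ell_0\equiv a_2$ and $\ell_1\equiv\cdots\equiv\ell_\nu\equiv1$ modulo $MQ$. Since $c_2$ is primitive, $\xi_2\neq1$. Taking the $\ell_i$ large, we get $\xi_2\not\equiv1\bmod\ell_i$.

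Fix $m_1$ such that all its multiples are sufficiently divisible for (\ref{units.say}), and such that $g^{m_1}\equiv1\bmod\ell_i$ and $g_{m_1}\equiv0\bmod2d(\ell_i-1)$ for every $i$. Set $\Theta(k):=\chi_2(\epsilon_{m_1k})$.

Let $\ell$ be one of the $\ell_i$. Then $\epsilon_{m_1}\in(1+\ell\Z_\ell)^2$, and $\epsilon_{m_1k}$ is its image under
$$
\sum_{i=0}^{k-1}g^{m_1i}=\sum_{i\geq1}\binom ki(g^{m_1}-1)^{i-1}.
$$
As $\ell$ is odd, the right side is a convergent power series in $k\in\Z_\ell$. So $\Theta$ extends to an analytic function $\Z_\ell\to1+\ell\Z_\ell$. It is not constant by (\ref{units.say}), so its image contains a nonempty open set. Since $\ell\nmid d$, the map $z\mapsto z^d/\xi_2$ is a homeomorphism from $\rho_2^2(1+\ell\Z_\ell)$ onto $1+\ell\Z_\ell$. Thus, for some $\kappa$, there are classes $b_i\bmod\ell_i^\kappa$ such that $b_i\equiv\rho_2^2\bmod\ell_i$ and
$$
z\equiv b_i\bmod\ell_i^\kappa\ \Rightarrow\ z^d/\xi_2\in\Theta(\Z_{\ell_i}).
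$$
Each $b_i$ is a square, and $b_i\not\equiv1\bmod\ell_i$.

\smallskip
{\it The number $A_1$.} By (\ref{sieve.lem}), there is a prime $p$ that splits completely in $F_{c_1}$, such that $p\equiv a_1\bmod MQ$, $p\equiv b_i\bmod\ell_i^\kappa$ for every $i$, and $\Lambda_p$ contains all squares. Set $A_1:=p$.

\smallskip
{\it The exponent $m$.} For each $i$, the equation $\Theta(k)=p^d/\xi_2$ has a solution in $\Z_{\ell_i}$. By the Chinese remainder theorem, there is an integer $k>0$ such that
$$
\xi_2\Theta(k)\equiv p^d\bmod\ell_i^{\,p}\qtq{for every $i$.}
$$
Set $m:=m_1k$. Then (\ref{units.say}.2) holds for every divisor $A_2$ of $(\ell_0\cdots\ell_\nu)^p$.

\smallskip
{\it The number $A_2$.} We have $\chi_1(\epsilon_m)=r^{2d}$ for some $r\in\Q^\times$. So (\ref{units.say}.1) holds if $A_2\equiv(\rho_1r)^{-2}\bmod p$. Now $p\equiv1\bmod4$ and $p$ is a square modulo $\ell_0$, so $\ell_0$ is a square modulo $p$. Since $\Lambda_p$ contains all squares, this congruence has a solution
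$$
A_2=\ell_0\ell_1^{k_1}\cdots\ell_\nu^{k_\nu}\qtq{with} 0\leq k_i<p.
$$
It also satisfies $A_2\equiv a_2\bmod MQ$. All conditions of (\ref{units.say}) hold, and the proof is complete. \qed
\end{say}

\section{Counting positive solutions}\label{count.sec}

Iterating a loxodromic automorphism gives points of enormous height. For counting we use instead an open subset of $S_0$ with a parabolic automorphism.

\begin{notation}
Let $\Phi_n$ denote the $n$-th cyclotomic polynomial, and $f(t):=\Phi_6(t)=t^2-t+1$. The surface
$$
Y:=\bigl(xy\zeta=x^2+y^2-x-y+1\bigr)\subset\A^3_\Z
$$
has the automorphism $\rho:(x,y,\zeta)\mapsto(y,\zeta y+1-x,\zeta)$. Note that $\zeta y+1-x=f(y)/x$.
\end{notation}

\begin{lem}\label{divisor.lem}
Let $u\geq2$ be an integer and $n\geq1$ odd. Let $w$ be a positive divisor of $f(u^n)$ such that $w\equiv-1\bmod u$. Define
$$
x_0:=u^{-n},\quad x_1:=wu^{1-n},\quad x_{k+1}:=f(x_k)/x_{k-1}.
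$$
Then $x_n,x_{n+1}$ are positive integers $\leq u^{7n^2}$, and they are the first 2 coordinates of a point of $S_0(\Z)$.
\end{lem}

Proof. In $\Z[1/u]$ the number $x_0$ is a unit and $x_1\mid f(x_0)$. So $(x_0,x_1)$ gives a point of $Y(\Z[1/u])$. Applying $\rho$, all $x_k$ lie in $\Z[1/u]$. They are clearly positive.

Set $w_k:=u^{n-k}x_k$. Then $w_0=1$, $w_1=w$, and
$$
w_{k+1}w_{k-1}=w_k^2-u^{n-k}w_k+u^{2(n-k)}.
$$
By induction, for $k\leq n$ the $w_k$ are integers and $w_k\equiv(-1)^k\bmod u$. Thus $x:=x_n$ is an integer and $u\mid x+1$. Next, $y:=x_{n+1}=uf(x)/w_{n-1}$ lies in $\Z[1/u]$, and $w_{n-1}$ is prime to $u$. So $y$ is an integer dividing $uf(x)$, hence also $x^3+1$. Finally $x$ is prime to $u$ and divides $f(y)$ in $\Z[1/u]$, so $x\mid y^3+1$. Since $x,y$ are coprime, $xy\mid x^3+y^3+1$.

For the size, $u^{1-n}\leq x_1\leq u^{n+1}$, so $\zeta\leq u^n(x_1+x_1^{-1})\leq2u^{2n+1}$. Since $x_{k+1}\leq\zeta x_k+1$, both $x$ and $y$ are at most $u^{n+1}(\zeta+1)^n\leq u^{7n^2}$. \qed

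\begin{exmp}
For $u=2$, every divisor of $4^n-2^n+1$ is allowed. If $n=3$ and $w=1$, the sequence is $\frac18,\frac14,\frac{13}2,147,3302$, and we get $(147,3302,74178)\in S_0(\Z)$.
\end{exmp}

It is well known that numbers like $4^n-2^n+1$ have very many divisors when $n$ is highly composite. In order to avoid thin sets, we also need to control residue classes.

\begin{prop}\label{count.prop}
Let $M\geq1$ be prime to 6. Let $\alpha,\beta\in\Z/M$ be such that $\alpha$, $\alpha-1$, $\beta$, $f(\alpha)$ and $f\bigl(\beta/f(\alpha)\bigr)$ are units. Then the lower bound of Theorem~\ref{count.thm} holds for the points of $S_0(\Z)$ with $1\leq x,y\leq N$ and $(x,y)\equiv(\alpha,\beta)\bmod M$.
\end{prop}

Proof. Let $P$ be divisible by 6, by $\varphi(M)$, and by the order of $\rho$ on $Y(\Z/M)$. Choose a prime $u'\nmid MP$ such that $u:=2u'\equiv\beta/f(\alpha)\bmod M$. Then choose a prime $q$ such that
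\begin{enumerate}
\item $q\equiv\alpha\bmod M$ and $q\equiv67\bmod72$,
\item $q\equiv-1$ modulo $u'$, and modulo each prime that divides $P$ but not $6M$, and
\item $u$ is not a cube modulo $q$.
\end{enumerate}
This is possible by Chebotarev's theorem, since $u^{1/3}\notin\Q^{\rm ab}$. We have $\leg2q=-1$ and $\leg{u'}q=\leg{-q}{u'}=1$, so $u$ is not a square modulo $q$ either. Also, $e:=(q-1)/6$ is prime to $P$. Choose a positive multiple $n_0$ of $e$ with $n_0\equiv1\bmod P$. Then $V:=u^{n_0}$ has order 6 modulo $q$, that is, $q\mid f(V)$.

Let $n_1$ be the product of the first $k$ primes $\equiv1\bmod P$, and $n:=n_0n_1$. For $j\mid n_1$ we have
$$
\prod_{i\mid j}\Phi_{6i}(V)=f(V^j)\equiv f(u)\bmod M.
$$
Since $f(u)$ is a unit modulo $M$, induction gives $\Phi_{6j}(V)\equiv1\bmod M$ for $j>1$. Clearly $\Phi_{6j}(V)\equiv1\bmod u$. So, for every set $I$ of divisors $j>1$ of $n_1$, the number
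$$
w_I:=q\prod_{j\in I}\Phi_{6j}(V)
$$
divides $f(u^n)$, is $\equiv-1\bmod u$, and is $\equiv\alpha\bmod M$. By Zsigmondy's theorem, for $j>1$ the number $\Phi_{6j}(V)$ has a prime factor that divides no $\Phi_i(V)$ with $i<6j$. Thus the $w_I$ are distinct.

Apply (\ref{divisor.lem}) to the $w_I$. The recursion is reversible, so we get $2^{2^k-1}$ distinct points. Since $n\equiv1\bmod P$, each of them satisfies
$$
(x_n,x_{n+1})\equiv(x_1,x_2)\equiv\bigl(\alpha,uf(\alpha)\bigr)\equiv(\alpha,\beta)\bmod M.
$$

Given $N$, take the largest $k$ for which $u^{7n^2}\leq N$. By the prime number theorem for progressions, $\log n_1\sim k\log k$. Hence $\log\log N\sim2k\log k$, and
$$
\log\log\bigl(2^{2^k-1}\bigr)\sim\frac{\log2}{2}\cdot\frac{\log\log N}{\log\log\log N}.
$$
Since $\frac12\log2>\frac13$, the bound follows. \qed

\begin{say}[Proof of Theorem~\ref{count.thm}]
Projection to the $(x,y)$-plane is birational. So we may assume that $Z$ is a finite union of sets $Z_i\subset\A^2(\Q)$, each of which either lies on a curve, or is the image of the rational points of a geometrically irreducible, finite cover of degree $\geq2$.

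By \cite[Sec.3.6]{Ser}, for each $i$ there are a $c_i<1$ and infinitely many primes $p$ such that the integral points of $Z_i$ lie in at most $c_ip^2$ classes modulo $p$. The conditions of (\ref{count.prop}) exclude only $O(p)$ classes. So we can choose distinct primes $p_i>3$, and allowed classes modulo $p_i$ that miss $Z_i$. Now apply (\ref{count.prop}) with $M=\prod p_i$. \qed
\end{say}

\begin{say}[Affine lines]
The heuristic of \cite{BW} predicts a power of $\log N$ after the images of all $\Z$-morphisms $\A^1\to S_0$ are removed. None of the affine lines found in \cite{KVP} meets the positive octant. By Theorem~\ref{count.thm}, either some other affine line does, or this prediction also fails for $S_0$. We do not know which of these happens.
\end{say}

\end{document}
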